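# Rigidity and Swan conductors of epipelagic Kloosterman sheaves in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yun attached a local system on $\mathbb G_m$ to each epipelagic datum for a quasi-split group, and conjectured that it is rigid. We prove that all these local systems are cohomologically rigid and have the inertia invariants and adjoint Swan conductor predicted by Reeder and Yu. We add no hypothesis on the characteristic, the parahoric or the multiplicative character. For the trivial character, we also extend Yun's computation of the tame monodromy from split to quasi-split groups. The method also bounds the deformations of the eigenvalue of any Hecke eigensheaf by the self-extensions of the eigensheaf.

## 1. Introduction

### 1.1. The problem

We use the setting of [Y], with the numbering of its January 2014 arXiv version. Let $k=\mathbb F_q$ have characteristic $p$, and let $j:U=\mathbb G_m\hookrightarrow X=\mathbb P^1$. Let $\mathbb G$ be a pinned split reductive group with almost simple derived group and root system $\Phi$. Let $\sigma$ be a pinned automorphism of order dividing $q-1$, with $X^*(Z\mathbb G)^\sigma=0$. These data define a quasi-split group $G$ over $U$, split by a Kummer cover.

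Let $P\supset P^+\supset P^{++}$ be the first Moy–Prasad subgroups of a standard parahoric at $\infty$. Put $L=P/P^+$ and $V_P=P^+/P^{++}$, and let $1/m$ be the depth of $V_P$. Let $\phi\in V_P^*(k)$ be *stable*, meaning that its $L$-orbit is closed and its stabilizer is finite. Let $\chi$ be a multiplicative character as in [Y, §2.6].

Yun's main theorem [Y, Theorem 3.5] constructs a Hecke eigensheaf whose eigenvalue is an ${}^LG$-local system $\mathrm{Kl}(\chi,\phi)$ on $U$. The corresponding automorphic representation is epipelagic at $\infty$.

Throughout, $\hat G$ denotes the **adjoint quotient** of the dual group, $\hat{\mathfrak g}$ its Lie algebra, and $\mathrm{Ad}$ the associated local system. The centre of the full dual Lie algebra only contributes nontrivial Kummer sheaves, which affect neither prediction below. We write $I_0,I_\infty$ for the inertia groups. Cohomology is taken over $\bar k$, and $j_*\mathrm{Ad}$ is the underived direct image. The predictions of [RY, §7.1] and [Y, §§2.5, 5] are
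$$\hat{\mathfrak g}^{I_\infty}=0,\qquad \mathrm{Swan}_\infty(\mathrm{Ad})=\dim L, \tag{RY}$$
$$H^*(X,j_*\mathrm{Ad})=0. \tag{Rig}$$
Here $\dim L=\#\Phi/m$. For large $p$, see the proof of [Y, Proposition 5.2]. The equality then holds for all $p$, because the existence of stable functionals is independent of $p$ [FR, Fi].

### 1.2. Previous results

* For split $G$ and Iwahori $P$, the predictions follow from Heinloth–Ngô–Yun [HNY] and Xu–Zhu [XZ].
* For split $G$ and $\chi=1$, Yun found the monodromy at $0$. For large $p$ he showed that (RY) implies (Rig) [Y, Theorem 4.7, Proposition 5.2].
* Yun and Fu–Gu [FG] computed Euler characteristics in the standard representations of classical groups.
* Building on Chen–Yi [CY], Xu–Yi [XY] proved (RY) and (Rig) when $G$ is split, $\chi=1$, $p\nmid m$, and the order $m$ stable gradings of both $\mathfrak g$ and $\hat{\mathfrak g}$ have Kac coordinate $s_0=1$. In that range they also describe the wild monodromy and obtain results on physical rigidity.
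* Cotner–Feng [CF] computed inertial Fargues–Scholze parameters of tame supercuspidals. For tame groups this covers all supercuspidals when $p$ does not divide the order of the Weyl group. Through local–global compatibility [LH], it determines the monodromy at $\infty$ in that range.
* Tam [Ta] proved the Swan conductor identity for the endoscopic parameters of classical $p$-adic groups with $p$ odd.

### 1.3. New results

Let $u_P$ be the unipotent class of $\hat G^\sigma$ that Lusztig's bijection attaches to the two-sided cell of the longest element of the Weyl group of $L$ [Y, Definition 4.4].

**Theorem A.** *For all $k,G,P,\chi,\phi$ as in §1.1, the following hold.*

1. *$H^*(X,j_*\mathrm{Ad})=0$. That is, $\mathrm{Kl}(\chi,\phi)$ is cohomologically rigid.*
2. *$\hat{\mathfrak g}^{I_\infty}=0$ and $\mathrm{Swan}_\infty(\mathrm{Ad})=\dim L$.*
3. *$\mathrm{Ad}$ is tame at $0$, and $\dim\hat{\mathfrak g}^{I_0}=\dim L$.*
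4. *If $\chi=1$, a generator of tame inertia at $0$ lying over $\sigma$ maps to a conjugate of $u\sigma$, with $u\in u_P$.*

The theorem includes the wild cases $p\mid m$ in all types. For example, take $G=E_8$ and $(m,p)=(2,2),(3,3),(5,5)$. For every stable $\phi$, the adjoint Swan conductors are $120$, $80$ and $48$ respectively. Part (4) proves the non-split case of the conjecture in [Y, §4.9] for $\chi=1$. We make no claim about physical rigidity, or about the exact conjugacy class at $0$ when $\chi\ne1$.

The second result applies to any curve and any level structure of the kind described in §2. It gives a general passage from automorphic to cohomological rigidity, in the spirit of [Y2].

**Theorem B.** *If $A\neq0$ is a Hecke eigensheaf and $\mathrm{Ad}$ is the adjoint local system of its eigenvalue, then*
$$\dim H^1(X,j_*\mathrm{Ad})\le\dim\mathrm{Ext}^1(A,A).$$

### 1.4. Method

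The derived Satake category contains a morphism $c$ of degree two from the unit to the adjoint object. It fails to commute with Hecke operators by the class of the diagonal of the curve. We extend $c$ across the ramified points. Since the automorphic category is that of vector spaces, the commutator vanishes. Hence the diagonal class vanishes, and with it the cohomology.

The commutator relation is a global form of the deformation by loop rotation in Bezrukavnikov–Finkelberg [BF]. Relations of this type were developed by Liu–Wang [LW], Wang [Wa] and Liu [Li] to study periods and cycles on shtukas. We prove the version we need directly. Its extension across wild level structures and its application to rigidity appear to be new. Lemma 4 is Yun's exactness argument. Section 6 uses Bezrukavnikov's idea [Be] of identifying a unipotent class through weights.

## 2. Hecke kernels

In §§2–4, $X$ is any smooth projective geometrically connected curve over $k$. Let $\Sigma\subset X(k)$ be finite and $U=X-\Sigma$. The group $G/U$ is the quasi-split form of $\mathbb G$ defined by a geometrically connected finite étale Galois cover, whose group acts by pinned automorphisms. Let $\Theta$ be the image of that group in $\mathrm{Aut}(\hat{\mathfrak g})$, and put $\mathsf G=\hat G\rtimes\Theta$.

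Let $\mathcal G$ be a smooth affine model of $G$ over $X$ with connected fibres, and let $\mathrm{Bun}$ be the stack of $\mathcal G$-bundles.

We use constructible $\overline{\mathbb Q}_\ell$-complexes over $\bar k$, and omit Tate twists except when discussing weights. Derived categories carry their standard $\infty$-categorical enhancement [LZ]. Functors on complexes are derived.

**Twists.** Fix a connected commutative linear algebraic group $M$, a homomorphism $\prod_{s\in\Sigma}L_s^+\mathcal G\to M$, and a character of $M(k)$. Let $\mathcal L$ be the corresponding character sheaf on $M$.

For an $M$-torsor $Q\to Y$, let $D(Y,Q)$ be the $(M,\mathcal L)$-equivariant derived category of $Q$. It is a direct summand of the derived category of an $M(k)$-gerbe over $Y$, so the usual operations, perversity and weights are available. Tensor product adds the torsors. A trivialization of $Q$ identifies $D(Y,Q)$ with $D(Y)$.

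Each bundle $\mathcal E$ defines an $M$-torsor $Q(\mathcal E)$. The automorphic category is $D(\mathrm{Bun},Q)$, and the Ext group in Theorem B is taken there.

**Kernels.** The Hecke stack $\mathrm{Hk}$ classifies $(x,\mathcal E,\mathcal E',\beta)$, where $x\in X$ and $\beta$ is an isomorphism of the two bundles away from $x$. We allow $x\in\Sigma$. Let $h,h'$ be the two projections to $\mathrm{Bun}$.

Replacing $X$ by its completion along $x+\Sigma$ gives the local Hecke stack $\mathrm{hk}\to X$. This is a quotient of the Beilinson–Drinfeld Grassmannian $\mathrm{Gr}\to X$. On any bounded part, the group acts through a smooth affine jet group $H/X$ with connected fibres.

A *kernel* is an object $F\in D(\mathrm{hk},Q(\mathcal E')-Q(\mathcal E))$ with bounded support. It acts by
$$T_FA=(x,h')_!(F\otimes h^*A)\in D(X\times\mathrm{Bun},Q).$$
Trivializing $\mathcal E$ to high order along $x+\Sigma$ gives the following fact.

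**(K)** *Smooth-locally on $\mathrm{Hk}$, the complex $F\otimes h^*A$ is a smooth pullback of $F|_{\mathrm{Gr}}\boxtimes A$.*

Let $e$ be the unit section and $\delta=e_*\overline{\mathbb Q}_\ell$. Over $U$ the twist is trivialized by $\beta$. Geometric Satake [MV], [HNY, Appendix B] gives kernels $S_V$ over $U$ for $V\in\mathrm{Rep}(\mathsf G)$. They are universally locally acyclic over $U$, with fibres the perverse sheaves $\mathrm{IC}_V$ of weight zero. Write $T_V=T_{S_V}$ and $S=S_{\hat{\mathfrak g}}$.

A *Hecke eigensheaf* with eigenvalue a $\mathsf G$-local system $E$ is an object $A$ with isomorphisms $T_VA\cong E_V\boxtimes A$, natural in $V$ and compatible with the symmetric tensor structure [Y, Definition 3.4]. Thus the fusion isomorphism $T_VT_WA\cong T_WT_VA$ becomes the identity of $E_W\boxtimes E_V\boxtimes A$. On the diagonal one recovers the isomorphism for $W\otimes V$.

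## 3. The commutator relation

**Lemma 1.** *The complex $e^!\mathrm{IC}_{\hat{\mathfrak g}}$ lies in even degrees $\ge2$, and its $H^2$ is a line of weight $2$. Restriction to a fibre identifies $\mathrm{Hom}(\delta|_U,S[2])$ with this line.*

*Proof.* By [L1], the cohomology of this costalk occurs in degrees twice the exponents of $\hat{\mathfrak g}$. The smallest exponent is $1$, with multiplicity one.

The complement of the base point is paved by Iwahori orbits. By parity vanishing it has no odd cohomology with coefficients in $\mathrm{IC}_{\hat{\mathfrak g}}$. Hence our line injects into $H^2(\mathrm{Gr}_{\mathbb G},\mathrm{IC}_{\hat{\mathfrak g}})$, and has weight $2$.

Under Satake, this $H^2$ is the sum of the simple root spaces of $\hat{\mathfrak g}$. Cup product with the ample class is $\mathrm{ad}(n)$, where $n$ is the principal nilpotent defining the pinning [YZ], [HNY, Appendix B]. This operator kills classes supported at a point. Our line is therefore spanned by $n$, and $\Theta$ acts trivially on it.

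So the lowest cohomology sheaf $\mathcal H^2(e^!S)$ is constant of rank one. Its space of global sections is $\mathrm{Hom}(\delta|_U,S[2])$. ∎

Fix a generator of this line, and let $c:\delta|_U\to S[2]$ be the resulting morphism.

Let $U\subset X'\subset X$ be open. Suppose that $F$ is a kernel over $X'$ extending $S$, and that $\tilde c:\delta\to F[2]$ extends $c$. Fix $V\in\mathrm{Rep}(\mathsf G)$. We work on the local Hecke stack with two moving points $(x,y)\in X'\times U$. Let $\Delta\cong U$ be the diagonal.

A kernel $F'$ at $x$ can be convolved with $S_V$ at $y$ in two ways. In $F'*_1S_V$ we modify first at $x$, and in $F'*_2S_V$ we modify first at $y$. These act as $T_VT_{F'}$ and $T_{F'}T_V$ respectively. Away from $\Delta$ both equal $F'\boxtimes S_V$, naturally in $F'$.

Take $F'=\delta$ or $F'=F$. Over $U\times U$, the resulting four objects are the usual fusion products. They are universally locally acyclic and fibrewise perverse, and restrict on $\Delta$ to $S_V$ or $S_{\hat{\mathfrak g}\otimes V}$. For any two of them, say $\mathcal X$ and $\mathcal Y$, we have $\Delta^!\mathcal Y=\Delta^*\mathcal Y[-2]$. This gives a fibre sequence
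$$R\mathrm{Hom}(\Delta^*\mathcal X,\Delta^*\mathcal Y)[-2]\xrightarrow{\ \mathrm{gys}\ }R\mathrm{Hom}(\mathcal X,\mathcal Y)\to R\mathrm{Hom}(\mathcal X|_{x\ne y},\mathcal Y|_{x\ne y}). \tag{1}$$
Its first term lies in degrees $\geq2$. So the identifications away from $\Delta$ extend, uniquely up to contractible choice, to isomorphisms
$$\mathcal A:=\delta*_1S_V\cong\delta*_2S_V,\qquad \mathcal B:=F*_1S_V\cong F*_2S_V.$$

The morphism $\tilde c$ induces $c_1,c_2:\mathcal A\to\mathcal B[2]$. Naturality in $F'$ gives a specified homotopy between them away from $\Delta$. By (1), this homotopy defines an element
$$D_V\in\mathrm{Hom}(S_V,S_{\hat{\mathfrak g}\otimes V})=\mathrm{Hom}_{\mathsf G}(V,\hat{\mathfrak g}\otimes V)$$
such that
$$c_1-c_2=\mathrm{gys}(D_V). \tag{2}$$

**Proposition 2.** *For some $V$, we have $D_V\ne0$.*

*Proof.* The construction of $D_V$ is natural in $V$. It commutes with étale localization on the curve near a point of $\Delta$, where $\Sigma$ and the twist play no role. As a $\hat G$-map, $D_V$ therefore depends only on $\mathbb G$, on $V|_{\hat G}$, and on our generator.

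We may thus assume that $X=U=\mathbb P^1$ and $G=\mathbb G$. It suffices to find an irreducible representation $V$ of $\hat G$ with $c_1\ne c_2$. In the original setting, any representation of $\mathsf G$ containing it will then work.

Let $T\subset B\subset\mathbb G$ be the torus and Borel subgroup, and let $Y_\mu\subset\mathrm{Gr}_{\mathbb G}$ be the semi-infinite orbits. We use these facts from [MV]:

* $\overline{Y_0}=\bigcup_{\mu\le0}Y_\mu$.
* $R\Gamma_c(Y_\mu,\mathrm{IC}_V)$ is the weight space $V_\mu$, placed in degree $\langle2\rho,\mu\rangle$.
* If $V$ is irreducible with lowest weight $\lambda$, its support meets $Y_\nu$ only for $\nu\ge\lambda$, and meets $Y_\lambda$ in one point.

*Step 1: a characteristic class.* The modifications of the $\mathbb G$-bundle induced from a $T$-bundle $\mathcal E$ contain a family of semi-infinite orbits $Y_0(\mathcal E)\to\mathbb P^1$. Apply compactly supported direct image along this family to $c$. We get a class
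$$\gamma(\mathcal E)\in H^2(\mathbb P^1,\hat{\mathfrak t}),$$
where $\hat{\mathfrak t}$ is the zero weight space of $\hat{\mathfrak g}$. It is pulled back from a universal class in
$$H^2(\mathbb P^1\times BT,\hat{\mathfrak t})=H^2(\mathbb P^1,\hat{\mathfrak t})\oplus\mathrm{Hom}(X_*(T),\hat{\mathfrak t}).$$
Let $\gamma_1$ be the second component. Fix $y\in\mathbb P^1$. If $\mathcal E_\lambda$ is the modification of the trivial bundle $\mathcal E_0$ by $\lambda$ at $y$, then
$$\gamma(\mathcal E_\lambda)-\gamma(\mathcal E_0)=\pm\gamma_1(\lambda)\,[y]. \tag{3}$$

Let $T'$ be the maximal torus of the derived group. The restriction of $\gamma_1$ to $X_*(T')$ is the image of $c$ under the first arrow in
$$H^*_{T'}(e^!\mathrm{IC}_{\hat{\mathfrak g}})\to H^*_{T',c}(Y_0,\mathrm{IC}_{\hat{\mathfrak g}})\to H^*_{T'}(e^*\mathrm{IC}_{\hat{\mathfrak g}}).$$
The base point is an isolated $T'$-fixed point. By the localization theorem, the composite is an isomorphism over the fraction field of $H^*(BT')$. Its source is free by parity, so the composite is injective.

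Hence $\gamma_1$ is nonzero on the coroot lattice. Choose an antidominant $\lambda$ in that lattice with $\gamma_1(\lambda)\ne0$, and let $V$ have lowest weight $\lambda$.

*Step 2: integrating $c_1$ and $c_2$.* Restrict to modifications of $\mathcal E_0$, with $y$ fixed and $x\in\mathbb P^1$ varying. Let $f:Y\to\mathbb P^1$ be the locally closed semi-infinite family of total degree $\lambda$. Its fibre is $\bigsqcup_{\mu+\nu=\lambda}Y_\mu\times Y_\nu$ for $x\ne y$, and $Y_\lambda$ for $x=y$. Put
$$I(\mathcal X)=f_!(\mathcal X|_Y)[\langle2\rho,\lambda\rangle].$$
Then $I(\mathcal A)=\overline{\mathbb Q}_\ell$.

In either space of two-step modifications, the preimage of $Y$ is stratified by pairs $(\mu,\nu)$ with $\mu+\nu=\lambda$. They record the semi-infinite orbits at $x$ and at $y$. Each stratum contributes the constant sheaf $\hat{\mathfrak g}_\mu\otimes V_\nu$ in degree zero. Thus $I(\mathcal B)$ is a lisse sheaf on $\mathbb P^1$, hence constant.

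For $x\neq y$, the two stratifications agree and their strata are open and closed. So both give the same decomposition $I(\mathcal B)=\bigoplus\hat{\mathfrak g}_\mu\otimes V_\nu$. Let $\mathrm{pr}$ be the projection onto $\hat{\mathfrak t}\otimes V_\lambda\cong\hat{\mathfrak t}$. On the supports we have $\nu\ge\lambda$, hence $\mu\le0$.

If we modify first at $x$, the stratum $(0,\lambda)$ is open in the support and contains the support of $\mathcal A$. It is $Y_0(\mathcal E_0)$, because the second modification is unique. Hence $\mathrm{pr}\circ I(c_1)=\gamma(\mathcal E_0)$.

If we modify first at $y$, this stratum is the closed locus where the first modification is $\mathcal E_\lambda$. It is $Y_0(\mathcal E_\lambda)$, and restriction to it induces $\mathrm{pr}$. Hence $\mathrm{pr}\circ I(c_2)=\gamma(\mathcal E_\lambda)$.

By (3), $c_1\ne c_2$. ∎

Fix such a $V$ until the end of §5. Since $\hat{\mathfrak g}$ is simple and $\mathsf G$ is reductive, $D_V$ defines a **split injection** $\hat{\mathfrak g}^*\to\mathrm{End}(V)$ of $\mathsf G$-modules.

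Let $A$ be an eigensheaf, and suppose $T_FA=K\boxtimes A$ for a complex $K$ on $X'$ extending $\mathrm{Ad}$. Let
$$[\Delta]_K\in H^2(X'\times U,K\boxtimes\mathrm{Ad}^\vee)$$
be the Gysin image of the identity section of $\mathrm{Ad}\otimes\mathrm{Ad}^\vee$ on $\Delta$. Apply (2) to $A$. By the projection formula and tensor compatibility,
$$T_V(\tilde c(A))-\tilde c(T_VA)=D_V([\Delta]_K)\boxtimes\mathrm{id}_A. \tag{4}$$
The two targets on the left are identified by the isomorphism $T_FT_VA\cong T_VT_FA$ constructed above.

## 4. Proof of Theorem B

We may assume that $d=\dim\mathrm{Ext}^1(A,A)$ is finite. Take $X'=U$, $F=S$ and $K=\mathrm{Ad}$. By Künneth,
$$c(A)=\sum_r a_r\boxtimes\xi_r\in\bigoplus_iH^i(U,\mathrm{Ad})\otimes\mathrm{Ext}^{2-i}(A,A).$$
We can arrange that at most $d$ of the $a_r$ have degree one. The left side of (4) is
$$\sum_r a_r\boxtimes\bigl(T_V(\xi_r)-\mathrm{id}_{E_V}\boxtimes\xi_r\bigr).$$

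Take the component of (4) in
$$H^1(U,\mathrm{Ad})\otimes H^1(U,\mathrm{End}\,E_V)\otimes\mathrm{End}(A).$$
Apply a retraction $\mathrm{End}\,E_V\to\mathrm{Ad}^\vee$ of $D_V$, and a linear form on $\mathrm{End}(A)$ sending the identity to $1$. We find that the $(1,1)$ component of $[\Delta]_{\mathrm{Ad}}$ is a sum of at most $d$ pure tensors.

By Poincaré duality, this component is, up to sign, the natural map $H^1_c(U,\mathrm{Ad})\to H^1(U,\mathrm{Ad})$. The image of that map is $H^1(X,j_*\mathrm{Ad})$. ∎

## 5. Vanishing for Kloosterman sheaves

Return to §1.1, with $\Sigma=\{0,\infty\}$. Let $\mathcal G$ have level $P^+$ at $\infty$, and level the opposite parahoric $P_0$ at $0$. Take $M=L^{\rm ab}\times V_P$ and $\mathcal L=\mathcal L_\chi\boxtimes\phi^*\mathrm{AS}$, where $\mathrm{AS}$ is the Artin–Schreier sheaf. The Grassmannian is ind-proper over $X-\infty$ [Ri].

The trivial bundle $\star$ is an open point of $\mathrm{Bun}$ with trivial automorphism group. Replace $\mathrm{Bun}$ by the connected component of $\star$. Our kernels preserve it, because $\hat G$ is adjoint. This component is smooth, so $\star$ is its only open point.

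The proof of [Y, Lemma 3.2] uses only equivariance under $V_P$. It shows that, for any variety $Z$, all objects of $D(Z\times\mathrm{Bun},Q)$ vanish outside $Z\times\star$. Thus Yun's eigensheaf $A$ is both the $!$-extension and the $*$-extension of $\overline{\mathbb Q}_\ell$ from $\star$, and
$$D(Z)\xrightarrow{\ \sim\ }D(Z\times\mathrm{Bun},Q),\qquad K\mapsto K\boxtimes A. \tag{5}$$
In particular $A$ is pure of weight zero. By (K) and properness, so is every $E_W$, for $W\in\mathrm{Rep}(\mathsf G)$.

The next lemma is the geometric form of Reeder and Yu's intertwining argument [RY, §2].

**Lemma 3.** *Every kernel on the fibre over $\infty$ is supported on finitely many points of $L_\infty G/P^+$.*

*Proof.* Suppose its stalk at $gP^+$ is nonzero. By equivariance, $\mathrm{AS}$ has trivial pullback to each connected subgroup of $P^+\cap gP^+g^{-1}$ under
$$u\mapsto\phi(g^{-1}ug)-\phi(u).$$
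By the Bruhat decomposition we may take $g=l_1nl_2$, with $l_i\in L$ and $n$ normalizing the maximal split torus. Let $\xi$ be the point of the apartment defining the Moy–Prasad filtration. Put $\phi_1=l_1^{-1}\phi$.

Suppose $n\xi\ne\xi$, and let $\lambda$ be a cocharacter that is a positive multiple of $n\xi-\xi$. Let $\alpha$ be an affine root occurring in $V_P$ whose gradient pairs positively with $\lambda$. Then $\alpha(n\xi)>\alpha(\xi)=1/m$. So its root subgroup lies in $P^+\cap nP^{++}n^{-1}$, and $\phi_1$ must vanish on the corresponding root space.

It follows that $\lim_{t\to0}\lambda(t)\phi_1$ exists. The limit lies in the closed orbit of $\phi$ and is fixed by $\lambda$. This contradicts stability.

Thus $n\xi=\xi$, and $g$ normalizes $P$. The displayed function is then a linear form on $V_P$, so it is zero, and $g$ fixes $\phi$. Only finitely many cosets $gP^+$ have this property, because $P$ has finite index in its normalizer and $\phi$ has finite stabilizer in $L$. ∎

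For a kernel $C$ on the neutral component of the fibre over $0$, define a complex of vector spaces $\varepsilon(C)$ by $T_CA=\varepsilon(C)\otimes A$.

**Lemma 4** (cf. [Y, Lemma 4.11]). *If $C$ is perverse, then $\varepsilon(C)$ lies in degree zero. If $C$ is pure of weight zero, so is $\varepsilon(C)$.*

*Proof.* In the fibre of $\mathrm{Hk}$ over $0$, the substack $h'^{-1}(\star)$ is open and ind-proper. Put $\Omega=h^{-1}(\star)\cap h'^{-1}(\star)$. This is the ind-affine group of automorphisms of $\star|_{X-0}$. It is open in $h^{-1}(\star)=L_0G/P_0$.

By (K), the complex $C\otimes h^*A$ is both the $!$-extension and the $*$-extension of its restriction to $h^{-1}(\star)$. Therefore
$$\varepsilon(C)=R\Gamma_c(\Omega,C\otimes h^*A)=R\Gamma(\Omega,C\otimes h^*A).$$
Artin vanishing gives the first assertion, and Deligne's weight estimates [De] give the second. ∎

Define a kernel $F$ over $X$ as follows. Across $0$, take the intermediate extension $j_{!*}(S[1])[-1]$ in the twisted category. Across $\infty$, extend by zero.

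**Proposition 5.** *The morphism $c$ extends to $\tilde c:\delta\to F[2]$.*

*Proof.* Let $i_s$ be the inclusion of the fibre over $s$. By the localization triangle, the obstructions are classes
$$o_s\in H^3(BH_s,e^!i_s^!F),\qquad s=0,\infty.$$

Near $0$, the complex $F$ is pure of weight zero. So $\mathcal H^b(e^!i_0^!F)$ has weights $\ge b$. The group $H_0$ is connected, and $H^a(BH_0)$ is pure of weight $a$. Hence the obstruction group has weights $\ge3$. The boundary map commutes with Frobenius, and $c$ has weight $2$ by Lemma 1. So $o_0=0$.

Near $\infty$, all our data are pulled back from the local Hecke stack defined by completing along $x+\infty$ only. It suffices to treat that stack, for which $H_\infty$ is a connected unipotent quotient of $P^+$. We have
$$i_\infty^!F=i_\infty^*Rj_*S[-1].$$
Since $j$ is affine and $S[1]$ is perverse, $i_\infty^*Rj_*S$ lies in perverse degrees $0$ and $1$. By Lemma 3 it has finite support. So $e^!i_\infty^!F$ lies in ordinary degrees $1$ and $2$. As $BH_\infty$ has no higher cohomology, the obstruction group is zero. ∎

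**Proposition 6.** *We have $H^*(X,j_*\mathrm{Ad})=0$ and $\hat{\mathfrak g}^{I_\infty}=0$. Moreover,*
$$\mathrm{Swan}_0(\mathrm{Ad})+\mathrm{Swan}_\infty(\mathrm{Ad})=\dim\hat{\mathfrak g}^{I_0}. \tag{6}$$

*Proof.* By (5), $T_FA=K\boxtimes A$ for a complex $K$ on $X$ extending $\mathrm{Ad}$. Base change gives $K_\infty=0$ and $K_0=\varepsilon(i_0^*F)$. The complex $i_0^*F$ is perverse, being the shifted restriction of an intermediate extension to a Cartier divisor. By Lemma 4, $K$ is a sheaf.

Let $K'\subset j_*\mathrm{Ad}$ be the subsheaf that agrees with $j_*\mathrm{Ad}$ away from $\infty$ and has zero stalk at $\infty$. There is a natural map $\iota:K\to K'$.

By (5), $\tilde c(A)=a\boxtimes\mathrm{id}_A$ for some $a\in H^2(X,K)$. Both $T_VT_FA$ and $T_FT_VA$ are identified with $K\boxtimes E_V\boxtimes A$. The isomorphism between them becomes an automorphism $\tau$ of the sheaf $K\boxtimes E_V$. By the eigensheaf property, $\tau$ is the identity over $U\times U$. Equation (4) now reads
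$$(1-\tau)\circ(a\boxtimes\mathrm{id}_{E_V})=D_V([\Delta]_K).$$
The sheaf $K'\boxtimes E_V$ has no nonzero subsheaf supported on $\Sigma\times U$, so $(\iota\boxtimes\mathrm{id})\circ(1-\tau)=0$. Since $D_V$ is a split injection, we conclude that
$$[\Delta]_{K'}=0.$$

Viewed as a correspondence, this class induces the natural maps $H^i_c(U,\mathrm{Ad})\to H^i(X,K')$. These maps are therefore zero. But they are surjective for $i=1$ and bijective for $i=2$. Hence
$$H^1(X,K')=H^2(X,K')=H^2_c(U,\mathrm{Ad})=0.$$
Since $\mathrm{Ad}$ is self-dual, also $H^0(U,\mathrm{Ad})=0$. Thus $R\Gamma(X,K')=0$.

The quotient $j_*\mathrm{Ad}/K'$ is the skyscraper sheaf $\hat{\mathfrak g}^{I_\infty}$. So $R\Gamma(X,j_*\mathrm{Ad})$ is $\hat{\mathfrak g}^{I_\infty}$, placed in degree zero. Its $H^0$ is also $H^0(U,\mathrm{Ad})=0$. This proves both vanishing statements. Formula (6) is the Grothendieck–Ogg–Shafarevich formula for $K'$. ∎

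## 6. The monodromy at zero for $\chi=1$

Assume $\chi=1$, so there is no twist at $0$. From now on $\sigma$ also denotes the generator of $\Theta$.

### 6.1. Notation and two cited results

The group $\hat G^\sigma$ is connected and adjoint. The affine Weyl group $W_a$ of $G(k(\!(t)\!))$ is the semidirect product of the Weyl group and the root lattice of $\hat G^\sigma$; see [Y, Remark 4.3].

Let $\mathcal H$ be its Hecke algebra over $\mathbb Z[v^{\pm1}]$, with positive Kazhdan–Lusztig basis $C_w$. A representation $V'$ of $\hat G^\sigma$ gives a Bernstein central element $z_{V'}\in\mathcal H$. Let $J$ be Lusztig's asymptotic algebra over $\mathbb C\cong\overline{\mathbb Q}_\ell$, with basis $t_w$. Let $\vartheta:\mathcal H\to J[v^{\pm1}]$ be his homomorphism. We use the standard properties of cells, of the $\mathbf a$-function and of $J$ from [L3, Chapters 14, 15, 18].

Let $w_P$ be the longest element of the Weyl group $W_P$ of $L$, let $a$ be its length, and let $\mathbf c$ be its two-sided cell. Then $\mathbf a(\mathbf c)=a$ is the dimension of the Springer fibre of $u_P$ [Y, Theorem 4.2, Lemma 4.5]. So for $u\in u_P$,
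$$\dim Z_{\hat G^\sigma}(u)=\mathrm{rank}\,\hat G^\sigma+2a=\dim L. \tag{7}$$
Let $\nu_P$ be the diagonal cocharacter of an $\mathrm{SL}_2\to\hat G^\sigma$ attached to $u_P$.

**(L)** (Lusztig [L2, Theorems 4.2, 4.8].) *For each simple $J$-module belonging to $\mathbf c$, there is a semisimple $s\in\hat G^\sigma(\mathbb C)$, commuting with this $\mathrm{SL}_2$, such that every $\vartheta(z_{V'})$ acts by $\mathrm{tr}(s\nu_P(v)\mid V')$.*

Lusztig works with the extended affine Weyl group, and the statement for $W_a$ follows by restriction. Changing conventions by dualizing $V'$, or by replacing $v$ with $-v$, only changes $s$.

**(HR)** (Haines–Richarz [HR, Main Theorem].) *Let $V=\mathrm{Ind}_{\hat G\rtimes\Theta'}^{\mathsf G}V_\mu$, where $\Theta'\subset\Theta$ fixes the highest weight $\mu$ and acts trivially on the highest weight line. Over $\mathbb F_{q^n}$, the semisimple trace of Frobenius on the nearby cycles $\Psi S_V$ at $0$ is the image of $z_{V^\sigma}$ in the $P_0$-Hecke algebra, at $v=q^{n/2}$.*

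By additivity, this holds for $\mathrm{Ind}_{\hat G}^{\mathsf G}V_0$ for every $V_0\in\mathrm{Rep}(\hat G)$. It also holds for $\hat{\mathfrak g}$. Indeed, with $\mu$ the highest root, $\hat{\mathfrak g}=V_\mu$ except in type ${}^2A_{2r}$, where $\hat{\mathfrak g}\oplus V_\mu=\mathrm{Ind}_{\hat G}^{\mathsf G}V_\mu$. In the rest of §6, $V$ is one of these representations.

### 6.2. A character of the Hecke algebra

Let $\mathcal D\subset W_a$ be the set of longest representatives of the $W_P$-double cosets. For $w\in\mathcal D$, put
$$B_w=C_w/\pi,\qquad \pi=v^{-a}\sum_{x\in W_P}v^{2\ell(x)},\qquad d_w=\ell(w)-a.$$
The $B_w$ form a basis of the parahoric Hecke algebra, with unit $B_{w_P}$. The weight zero intersection complex $\mathrm{IC}_w$ on $L_0G/P_0$ has trace function $(-1)^{d_w}B_w$.

Write $B_xB_y=\sum_z b_{xyz}(v)B_z$. Then $b_{xyz}$ is the graded multiplicity of $\mathrm{IC}_z$ in $\mathrm{IC}_x*\mathrm{IC}_y$. Its coefficients are nonnegative, and its exponents have the parity of $d_x+d_y+d_z$.

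Put $n_w=\dim\varepsilon(\mathrm{IC}_w)$. The functor $\varepsilon$ takes convolution to tensor product, so Lemma 4 gives
$$n_xn_y=\sum_zb_{xyz}(v)\,n_z. \tag{8}$$
Thus $\omega(B_w)=(-1)^{d_w}n_w$ defines an algebra homomorphism to $\mathbb Z[v^{\pm1}]$.

**Lemma 7.** *There is a semisimple $s\in\hat G^\sigma$ such that $\omega(z_{V'}B_{w_P})=\mathrm{tr}(s\nu_P(v)\mid V')$ for all $V'$.*

*Proof.* Suppose $n_z\ne0$. By (8) and positivity, $b_{xyz}$ is constant for all $x,y\in\mathcal D$.

Let $d$ be the distinguished involution in the left cell of $z$. It has the same right descent set as $z$, so $d\in\mathcal D$. The coefficient of $C_z$ in $C_zC_d$ has degree $\mathbf a(z)$, and equals $\pi b_{zdz}$. Hence $\mathbf a(z)=a$. Since $z\le_Lw_P$ and $z\le_Rw_P$, the element $z$ lies in both the left cell and the right cell of $w_P$. So $\omega$ is supported on $\mathcal D\cap\mathbf c$.

The element $t_{w_P}$ is idempotent, and $t_{w_P}Jt_{w_P}$ has basis $\{t_w:w\in\mathcal D\cap\mathbf c\}$. Its structure constants are the coefficients of $v^a$ in the $\pi b_{xyz}$. These are the $b_{xyz}$ themselves, which are constant for $z\in\mathbf c$. Therefore $t_w\mapsto\omega(B_w)$ is a character of this algebra. It is realized on $t_{w_P}\mathcal M$ for some simple $J$-module $\mathcal M$ belonging to $\mathbf c$.

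Write $z_{V'}B_{w_P}=\sum a_w(v)B_w$. The definition of $\vartheta$ gives
$$\vartheta(z_{V'})\,t_{w_P}=\sum_{w\in\mathcal D\cap\mathbf c}a_w(v)\,t_w.$$
So $\vartheta(z_{V'})$ acts on $t_{w_P}\mathcal M$ by $\omega(z_{V'}B_{w_P})$. Now apply (L). ∎

### 6.3. Proof of Theorem A(4)

By Grothendieck's monodromy theorem, the homomorphism $I_0\to\mathsf G$ has the form
$$g\mapsto r(g)\exp(t_\ell(g)N).$$
Here $r$ has finite image $R$, and $N\in\hat{\mathfrak g}^R$ is nilpotent. The group $R$ surjects onto $\Theta$. Choose an $\mathrm{SL}_2$ for $N$ centralizing $R$, with diagonal cocharacter $\nu$.

By properness and (K), the stalk of $E_V$ at the geometric generic point of the disc at $0$ is $\varepsilon(\Psi S_V)$, compatibly with the Galois action. The part on which inertia acts unipotently is $V^R$. Write $z_{V^\sigma}B_{w_P}=\sum a_w(v)B_w$. The trace formula for semisimple traces and (HR) give, for all $n\ge1$,
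$$\mathrm{tr}(\mathrm{Fr}^n\mid V^R)=\sum_w a_w(q^{n/2})(-1)^{d_w}\,\mathrm{tr}(\mathrm{Fr}^n\mid\varepsilon(\mathrm{IC}_w)).$$
The virtual multisets of Frobenius eigenvalues on the two sides therefore agree.

Replace each eigenvalue of weight $i$ by $v^i$. On the right we obtain $\omega(z_{V^\sigma}B_{w_P})$, by Lemma 4. On the left, purity of $E_V$ and [De, 1.8.4] identify the weight filtration with the monodromy filtration. Lemma 7 now gives
$$\mathrm{tr}(\nu(v)\mid V^R)=\mathrm{tr}(s\nu_P(v)\mid V^\sigma). \tag{9}$$

Take $V=\mathrm{Ind}_{\hat G}^{\mathsf G}V_0$ and $v=1$. With $R_0=R\cap\hat G$, we get
$$\frac1{|R_0|}\sum_{g\in R_0}\mathrm{tr}(g\mid V_0)=\mathrm{tr}(s\mid V_0)\qquad\text{for all }V_0\in\mathrm{Rep}(\hat G).$$
Distinct semisimple classes give linearly independent characters of the representation ring. So every element of $R_0$ is conjugate to $s$. Since $1\in R_0$, we obtain $s=1$ and $R_0=1$.

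In particular the monodromy is tame, and $R$ is generated by an element of $\hat G\sigma$ of the same order as $\sigma$. Taking $V=\hat{\mathfrak g}$ in (9) gives $\dim\hat{\mathfrak g}^R=\dim\hat{\mathfrak g}^\sigma$. When $\sigma\ne1$, the classes of such elements are classified by their fixed algebras [Ka, §8.6]:

| Type | Fixed algebras |
|---|---|
| ${}^2A_{2r}$ | $\mathfrak{so}_{2r+1}$ |
| ${}^2A_{2r-1}$ | $\mathfrak{sp}_{2r}$, $\mathfrak{so}_{2r}$ |
| ${}^2D_r$ | $\mathfrak{so}_{2i+1}\oplus\mathfrak{so}_{2r-2i-1}$ |
| ${}^2E_6$ | $\mathfrak f_4$, $\mathfrak{sp}_8$ |
| ${}^3D_4$ | $\mathfrak g_2$, $\mathfrak{sl}_3$ |

In each row, the pinned class is the unique one with the largest fixed algebra. After conjugation we may thus assume $R=\Theta$.

Now $\nu$ and $\nu_P$ are both cocharacters of $\hat G^\sigma$. Equation (9) for induced representations shows that they are conjugate in $\hat G$. Conjugate each within $\hat G^\sigma$ to be dominant. They are then dominant for $\hat G$, hence equal. The Dynkin cocharacter determines the unipotent class, so $\exp N\in u_P$. This proves Theorem A(4). ∎

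By (7), we have shown that for $\chi=1$,
$$\mathrm{Swan}_0(\mathrm{Ad})=0,\qquad\dim\hat{\mathfrak g}^{I_0}=\dim L. \tag{10}$$

## 7. End of the proof of Theorem A

Write $\mathrm{Ad}_\chi$ to show the dependence on $\chi$.

**Lemma 8.** *Both $\mathrm{Swan}_0(\mathrm{Ad}_\chi)$ and $\mathrm{Swan}_\infty(\mathrm{Ad}_\chi)$ are independent of $\chi$.*

*Proof.* Let $f:Z\to U$ be the support of $S$ in $h^{-1}(\star)\cap h'^{-1}(\star)$. As in [Y, Proposition 3.9], restricting the Hecke operator to $\star$ gives
$$\mathrm{Ad}_\chi=f_!(\mathcal F\otimes\mathcal N_\chi).$$
Here $\mathcal F$ is independent of $\chi$, and $\mathcal N_\chi$ is a pullback of the Kummer sheaf $\mathcal L_\chi$.

By Deligne's theorem [Il, §2], tensoring with a rank one local system of finite order prime to $p$ does not change the compactly supported Euler characteristic. So for every lisse sheaf $\mathcal T$ on $U$, the Euler characteristic of $\mathrm{Ad}_\chi\otimes\mathcal T$ is independent of $\chi$.

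To compare $\chi$ with $1$, take $\mathcal T=\mathrm{AS}(t^n)$, with $n$ prime to $p$ and larger than all slopes of $\mathrm{Ad}_\chi$ and $\mathrm{Ad}_1$ at $\infty$. The Euler characteristic is then
$$-\mathrm{Swan}_0(\mathrm{Ad}_\chi)-n\dim\hat{\mathfrak g}.$$
This proves the assertion at $0$. Taking $\mathcal T$ trivial then proves it at $\infty$. ∎

By (6) and (10), $\mathrm{Swan}_\infty(\mathrm{Ad}_1)=\dim L$. Lemma 8 now gives, for every $\chi$,
$$\mathrm{Swan}_0(\mathrm{Ad}_\chi)=0,\qquad\mathrm{Swan}_\infty(\mathrm{Ad}_\chi)=\dim L.$$
Applying (6) again gives $\dim\hat{\mathfrak g}^{I_0}=\dim L$. Together with Proposition 6, this proves parts (1)–(3). Part (4) was proved in §6.3. ∎
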